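\documentclass[11pt,reqno]{amsart}
\usepackage{times,amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\YM}{\mathrm{YM}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Sharp Estimate of Singular Sets in the Yang-Mills Plateau Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact simply connected Lie group and let $n\ge5$. We solve the Yang-Mills Plateau problem on the unit ball of $\R^n$ with the optimal bound on the singular set, which had been done only for $n=5$. For each boundary connection $\phi$ of finite energy there is a minimizer. The singular set of every minimizer $A$ is $(n-5)$-rectifiable and obeys the linear law $\cH^{n-5}(\Sing A)\le C(n,G)\int_{\Sph^{n-1}}|F_\phi|^2$. We also prove the sharp interior estimate $\|F_A\|_{L^{5/2,\infty}(B_{1/2})}\le C(n,G)$, whose constant depends neither on the energy nor on the boundary values. The main tool is a surgery on connections, performed in an energy minimizing Coulomb gauge.
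\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The Yang-Mills Plateau problem asks for a connection on a ball in $\R^n$ that minimizes $\int|F_A|^2$ among all extensions of a given connection on the boundary. For $n\le4$ it can be treated with K.~Uhlenbeck's Coulomb gauges \cite{U82}; see \cite{M92}. For $n\ge5$ the energy is supercritical, the bundle itself may become singular, and one needs a larger class of connections.

\begin{definition}
Let $G\subseteq \mathrm U(N)$ be a compact, connected and simply connected Lie group with Lie algebra $\mathfrak g$. A \emph{weak connection} on $\Omega$ is a $\mathfrak g$-valued $1$-form $A\in L^2(\Omega)$ whose distributional curvature $F_A=dA+A\wedge A$ lies in $L^2(\Omega)$. We write $A\in\cA(\Omega)$ and $\YM(A;\Omega)=\int_\Omega|F_A|^2$. A \emph{gauge} is a map $g\in W^{1,2}(\Omega,G)$, and it acts by $A^g=g^{-1}dg+g^{-1}Ag$.

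A point is \emph{regular} if $A^g$ is smooth near it for some local gauge $g$. The other points form the relatively closed set $\Sing A$. We call $A$ a \emph{minimizer in $\Omega$} if $\YM(A;\Omega)\le \YM(A';\Omega)$ whenever $A'\in\cA(\Omega)$ and $A'-A$ has compact support.
\end{definition}

M.~Petrache and T.~Rivi\`ere \cite{PR17} solved the problem for $n=5$: minimizers exist and their interior singularities are isolated. In \cite{PR18} they proved weak closure and approximation theorems in all dimensions, and left regularity to later work. Their class of connections is defined by an extra slicing condition, which is automatic by the Appendix.

For stationary connections, $\cH^{n-4}(\Sing A)=0$ was proved by Tao and Tian \cite{TT04} and by Meyer and Rivi\`ere \cite{MR03} under admissibility or approximability assumptions, and by Caniato and Rivi\`ere \cite{CR24} for weak connections in dimension five. The codimension conjectured by Tian \cite{T00} is five. To our knowledge this has remained open for minimizers in every dimension $n\ge6$. The missing step is strong compactness: one has to join two connections across a thin layer at a small cost, and the quadratic term of the curvature obstructs linear interpolation.

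We obtain this step from an idea of Y.~Wang \cite{W18}. For $\mathrm{SU}(2)$-bundles over $4$-manifolds, Wang minimized $\int|A^g|^2$ over all gauges and treated the minimizer as a twisted harmonic map into the group. Minimizing maps into $\mathrm{SU}(2)$ have universally bounded energy and are singular only in codimension four. This gave control of $A^g$ in every $L^p$, $p<4$, with no smallness of the curvature. We show that control with an exponent $p>3$ is what is needed to cut and paste connections in any dimension.

\subsection{Main results}
Let $n\ge5$, $\pi(x)=x/|x|$ and $\phi\in\cA(\Sph^{n-1})$. The cone $\hat\phi=\pi^*\phi$ is a weak connection on every ball, and
\begin{equation}\label{cone}
\YM(\hat\phi;B_1)=\frac1{n-4}\int_{\Sph^{n-1}}|F_\phi|^2 .
\end{equation}
The connections with tangential boundary value $\phi$ form the class
\[
\cA_\phi=\{A\in\cA(B_2):A=\hat\phi\text{ on }B_2\setminus B_1\}.
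\]

\begin{theorem}\label{main}
For $n\ge5$ and $\phi\in\cA(\Sph^{n-1})$, the functional $\YM(\cdot\,;B_1)$ attains its minimum on $\cA_\phi$. For every minimizer $A$, the set $\Sing A\cap B_1$ is countably $(n-5)$-rectifiable and
\begin{equation}\label{linearlaw}
\cH^{n-5}(\Sing A\cap B_1)\le C(n,G)\int_{\Sph^{n-1}}|F_\phi|^2 .
\end{equation}
If $F_\phi\in L^{(n-1)/2}$, in particular if $n=5$ or $\phi$ is smooth, then $\Sing A\cap B_1$ is compact.
\end{theorem}

This rests on the following local theorem, in which no bound on the energy is assumed.

\begin{theorem}\label{local}
Let $n\ge5$. There is $C=C(n,G)$ such that the following hold.
\begin{enumerate}
\item Every minimizer $A$ in $B_2$ satisfies $\YM(A;B_1)\le C$.
\item Every sequence of minimizers in $B_2$ has a subsequence that, after changes of gauge, converges in $L^2(B_1)$ to a minimizer in $B_1$. The curvatures converge strongly in $L^2(B_1)$.
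\item For every minimizer $A$ in $B_2$ the set $\Sing A$ is countably $(n-5)$-rectifiable, and
\[
|B_r(\Sing A\cap B_1)|\le Cr^5\quad(0<r\le1),\qquad \|F_A\|_{L^{5/2,\infty}(B_1)}\le C .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The exponents $5$ and $5/2$ are sharp. Petrache \cite{P15} proved that the cone over the standard $\mathrm{SU}(2)$-instanton on $\Sph^4$ is a minimizer, and it has $|F|=c|x|^{-2}$. By slicing, its product with $\R^{n-5}$ is a minimizer too.
\end{remark}

\begin{remark}
Estimate \eqref{linearlaw} and the universal bounds of Theorem \ref{local} appear to be new even for $n=5$. Their models for harmonic maps are the linear law of Almgren and Lieb \cite{AL88} and the energy bound of Hardt, Kinderlehrer and Lin \cite{HKL88}. The higher dimensional linear law of \cite{MMS19} uses the scaling invariant norm of the boundary map, and its authors ask whether the boundary energy suffices. Estimate \eqref{linearlaw} is of this stronger type.
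\end{remark}

\begin{remark}
Minimality involves only $\mathfrak g$, so all compact semisimple groups are covered. For a general compact group a minimizer splits into a semisimple part and a central part. The latter has harmonic curvature and no singularities. Hence the bounds on $\Sing A$ persist, while the universal bounds on $F_A$ fail. We make no claim about smoothness up to $\partial B_1$, or about stationary connections that do not minimize.
\end{remark}

\subsection{Preliminaries and terminologies}
Matrices carry the Hilbert-Schmidt norm, which induces a bi-invariant metric on $G$, and $|F|^2=\sum_{i<j}|F_{ij}|^2$. Constants may depend on $n$, $G$ and the exponents in use. For a ball $B$, the concentric ball with $t$ times the radius is $tB$. The Hardy-Littlewood maximal operator is $\cM$. We put
\[
[f]_{s,B}=\Big(\fint_B|f|^s\Big)^{1/s},\qquad \theta(x,r)=\theta_A(x,r)=r^{4-n}\int_{B_r(x)}|F_A|^2 .
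\]
Forms are rescaled by pull-back. By mollification, $d(f\omega)=df\wedge\omega+f\,d\omega$ when $f\in W^{1,2}\cap L^\infty$, $\omega\in L^2$ and $d\omega\in L^1$. Hence gauges preserve $\cA(\Omega)$ and minimality, and $F_{A^g}=g^{-1}F_Ag$.

We shall quote four known results.

\smallskip
\noindent\textbf{(Q1)} \cite[Theorem 6.2]{HL87}. Let $v\in W^{1,2}(B,\mathbb C^{N\times N})$ have $G$-valued trace. Since $G$ is simply connected, some $w\in W^{1,2}(B,G)$ has the same trace and satisfies $\|dw\|_{L^2}\le C\|dv\|_{L^2}$.

\smallskip
\noindent\textbf{(Q2)} Let $u:B_1\to G$ be an energy minimizing map. If $\|du\|_{L^2(B_1)}$ is small enough, then $\sup_{B_{9/10}}|du|\le C\|du\|_{L^2(B_1)}$ by \cite{SU82}. If $\|du\|_{L^2(B_1)}\le\Lambda$ and $q<4$, then $\|du\|_{L^q(B_{9/10})}\le C(\Lambda,q)$. The second statement is the estimate of Cheeger and Naber \cite{CN13} for targets that admit no nonconstant homogeneous minimizer defined on $\R^3$. That $G$ is such a target was proved by Schoen and Uhlenbeck \cite{SU84} for $\mathrm{SU}(2)$, and by Krantz \cite{K26} for all compact groups with bi-invariant metrics.

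\smallskip
\noindent\textbf{(Q3)} (Shen's form \cite[Theorem 4.2.3]{S18} of the method of \cite{CP98}.) Let $2<p<q$, $w\in L^2(4B_0)$ and $f\in L^p(4B_0)$. Suppose that for each ball $B$ with $4B\subseteq4B_0$ we can write $w=w_1+w_2$ on $2B$ with
\[
[w_1]_{q,2B}\le C_0[w]_{2,4B},\qquad [w_2]_{2,2B}\le\eta[w]_{2,4B}+[f]_{2,B}.
\]
If $\eta\le\eta_0(n,p,q,C_0)$, then $[w]_{p,B_0}\le C(n,p,q,C_0)\big([w]_{2,4B_0}+[f]_{p,4B_0}\big)$.

\smallskip
\noindent\textbf{(Q4)} (Absorption; see \cite[Section 2.8]{S96}.) For $\kappa\ge2$ there is $\delta(n,\kappa)>0$ with the following property. If $\mu$ is a finite measure on $B_{3/2}$ and $\mu(B)\le\delta\mu(\kappa B)+\gamma$ whenever $\kappa B\subseteq B_{3/2}$, then $\mu(B_1)\le C(n,\kappa)\gamma$.

\subsection{Outline of the proofs and techniques}
Sections \ref{prep}--\ref{epssec} develop the tools. We carry the gauge of \cite{W18} over to weak connections in any dimension, and show that in this gauge
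\[
\int_{B_1}|A|^p\le C\Big(1+\int_{B_2}|F_A|^{p/2}\Big),\qquad 3\le p<4 .
\]
The annular-bubble decomposition of \cite{W18} is replaced here by (Q3). We then deduce $\epsilon$-regularity.

The central step is in Section \ref{sursec}. Inside an open set $O$ we average $A$ at a scale $\sigma$ proportional to the distance from $\partial O$, and replace it by zero wherever the average is too large. The new curvature is at most $C\min\{\cM h,\sigma^{-2}\}$, where $h=|A|^2+|dA|$. For $H\ge0$ we have
\begin{equation}\label{onedim}
\int_0^\infty\min\{H,s^{-2}\}^2ds=\tfrac43H^{3/2},\qquad \int_0^\delta\min\{H,s^{-2}\}^2ds\le2\delta^{1/2}H^{7/4}.
\end{equation}
By the first formula a typical ball can be refilled at the cost $C\int h^{3/2}$. This grows only like the power $3/4$ of the energy, which forces the universal bound. By the second formula and the case $p=7/2$, a typical thin layer costs almost nothing. This gives strong compactness in Section \ref{cptsec}.

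Section \ref{singsec} derives the interior estimates by the method of Naber and Valtorta \cite{NV17}. In Section \ref{glsec} we show that a singular point at distance $r$ from the boundary forces $F_\phi$ to have size at least $cr^{-2}$ nearby in the $L^{7/4}$ mean. As $7/4<2$, the maximal theorem lets us sum over all scales, and \eqref{linearlaw} follows.

\section{Preparation}\label{prep}
This section records the basic properties of two minimization problems, one for the gauge and one for the connection. Up to and including Proposition \ref{morrey} we allow any $n\ge4$.

\subsection{Coulomb minimizers}
We start with the classical radial gauge, averaged over its center.

\begin{lemma}\label{radial}
If $B$ has radius $r$ and $A\in\cA(B)$, then $\|A^g\|_{L^2(B)}\le Cr\|F_A\|_{L^2(B)}$ for some gauge $g$.
\end{lemma}
\begin{proof}
Take $r=1$. For $f\ge0$ put $P_yf(x)=\int_0^1f(y+t(x-y))\,dt$. Integrating first in $x$ when $t\ge1/2$, and first in $y$ otherwise, gives
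\begin{equation}\label{segment}
\int_B\int_BP_yf(x)\,dx\,dy\le C\int_Bf .
\end{equation}
Dilating and mollifying $A$, we get smooth forms $A_j$ on $\overline B$ with $A_j\to A$ in $L^2$ and $dA_j\to dA$ in $L^1$. So $F_{A_j}\to F_A$ in $L^1$. Apply \eqref{segment} to $|F_A|^2$ and to $|F_{A_j}-F_A|$. We find $y\in B$ and a subsequence such that $\|P_y|F_A|\|_{L^2}\le C\|F_A\|_{L^2}$ and $P_y|F_{A_j}-F_A|\to0$ in $L^1$.

Let $b_j=A_j^{g_j}$ be in radial gauge about $y$, so that $|b_j|\le 2P_y|F_{A_j}|$. Then $b_j$ and $dg_j=g_jb_j-A_jg_j$ are equi-integrable. Along a subsequence, $g_j\to g$ a.e.\ and $b_j\rightharpoonup b$ in $L^1$, with $dg=gb-Ag$ and $|b|\le2P_y|F_A|$. Hence $g\in W^{1,2}$ and $A^g=b$.
\end{proof}

\begin{definition}
Following \cite{W18}, we call $A\in\cA(\Omega)$ a \emph{Coulomb minimizer} if $\int_\Omega|A|^2\le\int_\Omega|A^g|^2$ for every gauge $g$ equal to $1$ outside a compact subset of $\Omega$.
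\end{definition}

On a ball, the direct method gives a gauge that minimizes $\int|A^g|^2=\int|dg+Ag|^2$ among all gauges. We call it a \emph{minimal gauge}; it turns $A$ into a Coulomb minimizer. The variations $g=\exp(t\xi)$ show that Coulomb minimizers satisfy $d^*A=0$. A weak connection that is a strong $L^2_{\rm loc}$ limit of Coulomb minimizers is again one, because the same $g$ can be tested along the sequence.

\begin{lemma}\label{basic}
There is $p_0\in(2,3)$ such that every Coulomb minimizer $A$ in $2B$, where $B$ has radius $r$, satisfies
\begin{align}
[A]_{2,B}&\le Cr^{-1}+Cr[F_A]_{2,2B},\label{univA}\\
[A]_{p_0,\frac32B}&\le C[A]_{2,2B}+C[F_A]_{2,2B}^{1/2}.\label{gehring}
\end{align}
\end{lemma}
\begin{proof}
We argue as in \cite{HKL88}, with $B$ centered at $0$. By Lemma \ref{radial}, $A=b^u$ for a gauge $u$ and a form $b$ with $[b]_{2,2B}\le Cr[F_A]_{2,2B}$. Thus $|A|=|du+bu|$, and $u$ minimizes $\int|du+bu|^2$ under compactly supported changes.

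Let $\bar u$ be the mean of $u$ on $2B$. For $r\le t<t'<2r$ take a cutoff $\zeta$ between $B_t$ and $B_{t'}$. Apply (Q1) to $u-\zeta(u-\bar u)$ on $B_{t'}$ and compare. This gives
\[
\int_{B_t}|du|^2\le C\int_{B_{t'}\setminus B_t}|du|^2+\frac C{(t'-t)^2}\int_{2B}|u-\bar u|^2+C\int_{2B}|b|^2 .
\]
Filling the hole and iterating, we get $[du]_{2,B}\le Cr^{-1}[u-\bar u]_{2,2B}+C[b]_{2,2B}$. Since $u$ is bounded, \eqref{univA} follows.

With $s=2n/(n+2)$, we claim that
\begin{equation}\label{reverse}
[A]_{2,B}\le C[A]_{s,2B}+C[F_A]_{2,2B}^{1/2}.
\end{equation}
If $r^2[F_A]_{2,2B}\le16$, this follows from the estimate for $du$ and the Sobolev-Poincar\'e inequality. Otherwise cover $B$ by balls of radius $t=[F_A]_{2,2B}^{-1/2}<r/4$ whose doubles have bounded overlap. Summing \eqref{univA} over them gives $[A]^2_{2,B}\le Ct^{-2}+Ct^2[F_A]^2_{2,2B}\le C[F_A]_{2,2B}$.

Inequality \eqref{reverse} holds on all smaller balls as well. Its last term is bounded by the infimum over the ball of $Cf$, where $f=\cM(1_{2B}|F_A|^2)^{1/4}$. The weak type inequality for $\cM$ gives $[f]_{3,2B}\le C[F_A]^{1/2}_{2,2B}$. Gehring's lemma \cite[Chapter V]{G83} now yields \eqref{gehring}.
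\end{proof}

A flat Coulomb minimizer on a ball has the form $u^{-1}du$ by Lemma \ref{radial}, and $u$ is then an energy minimizing map. By \eqref{univA} and (Q2), a flat Coulomb minimizer in $B_{3/2}$ therefore satisfies
\begin{equation}\label{flat}
[A]_{q,B_1}\le C_q\min\{[A]_{2,B_{3/2}},1\},\qquad q<4 .
\end{equation}

\subsection{Basic properties of Yang-Mills minimizers}
Let $A\in\cA(\Omega)$ and $F=F_A$, and let $\Phi_t$ be the flow of $X\in C_c^\infty(\Omega,\R^n)$. A change of variables gives
\begin{equation}\label{firstvar}
\frac d{dt}\Big|_{t=0}\YM(\Phi_{-t}^*A;\Omega)=\int_\Omega|F|^2\operatorname{div}X-2\sum_{i,j}\langle\iota_{e_i}F,\iota_{e_j}F\rangle\,\partial_iX^j .
\end{equation}
For a minimizer this vanishes. Radial fields $X$ then give Price's monotonicity formula (see \cite{T00}):
\begin{equation}\label{mono}
\theta(y,R)-\theta(y,r)=2\int_{B_R(y)\setminus B_r(y)}|z-y|^{2-n}|\iota_{z-y}F(z)|^2\,dz .
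\end{equation}
Also $A+t\xi\in\cA(\Omega)$ for every smooth compactly supported $\xi$. So a minimizer solves the Yang-Mills equation $d^*F=A*F$ in distributions, where $*$ denotes a bilinear map with constant coefficients.

\section{$L^p$-estimate of Coulomb minimizers}\label{lpsec}
The goal of this section is the following estimate.

\begin{theorem}\label{lp}
Let $3\le p<4$. Every Coulomb minimizer $A$ in $B_2$ satisfies
\[
\int_{B_1}|A|^p\le C\Big(1+\int_{B_2}|F_A|^{p/2}\Big).
\]
\end{theorem}

Fix $q\in(p,4)$. We first approximate $A$ on every ball by a form that is controlled in $L^q$.

\begin{lemma}\label{approx}
There is $C_0$, and for each $\epsilon>0$ there is $C_\epsilon$, with the following property. If $A$ is a Coulomb minimizer in $2B$ and $B$ has radius $r$, then some form $V$ on $B$ satisfies
\[
[V]_{q,B}\le C_0\min\{[A]_{2,2B},r^{-1}\},\qquad [A-V]_{2,B}\le\epsilon[A]_{p_0,\frac32B}+C_\epsilon[F_A]_{1,2B}^{1/2}.
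\]
\end{lemma}
\begin{proof}
By scaling take $B=B_1$. Put $\lambda=[A]_{p_0,B_{3/2}}$.

\emph{Step 1: the case $\lambda\le L$, with $C_\epsilon$ allowed to depend on $L$.} Suppose that the claim fails for $A_j$ with $C_\epsilon=j$. Since $V=0$ does not work, we have $\lambda_j>0$ and $\|F_{A_j}\|_{L^1}\le Cj^{-2}\lambda_j^2$. The forms $a_j=A_j/\lambda_j$ are bounded in $L^{p_0}(B_{3/2})$, and
\[
d^*a_j=0,\qquad da_j=\lambda_j^{-1}F_{A_j}-\lambda_j\,a_j\wedge a_j .
\]
The right side is bounded in $L^1$, and $d+d^*$ has a locally integrable fundamental solution. So $(a_j)$ is precompact in $L^1_{\rm loc}$, and hence in $L^2(B_{3/2})$.

Pass to limits $a_j\to a$ and $\lambda_j\to\lambda_\infty$. If $\lambda_\infty=0$, then $a$ is harmonic. If $\lambda_\infty>0$, then $\lambda_\infty a$ is a flat Coulomb minimizer and \eqref{flat} applies. In both cases $V=\lambda_ja$ satisfies the first inequality for large $j$, with $C_0$ independent of $L$ and $\epsilon$. Also $[A_j-V]_{2,B_1}=o(\lambda_j)$. This is a contradiction.

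\emph{Step 2: the case $\lambda>4K$, with $K=K(\epsilon)$ large.} Cover $B_1$ by balls $D$ of radius $K/\lambda$, centered in $B_1$, whose doubles have bounded overlap. If $[A]_{p_0,\frac32D}\le K\lambda$, we apply Step 1 to $D$, rescaled, with $L=K^2$ and with $K^{-2}$ in place of $\epsilon$. It gives
\[
[A]_{2,D}^2\le CK^{-2}\lambda^2+C_K[F_A]_{1,2D}.
\]
The other balls have total volume at most $CK^{-p_0}$. By H\"older's inequality they contribute at most $CK^{2-p_0}\lambda^2$ to $\int|A|^2$. Altogether $[A]^2_{2,B_1}\le CK^{2-p_0}\lambda^2+C_K[F_A]_{1,B_2}$, and $V=0$ works when $K$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lp}]
Let $8B_0\Subset B_2$. For each ball with $4B\subseteq4B_0$, split $A=V+(A-V)$ on $2B$ by Lemma \ref{approx}. We use (Q3) twice.

By \eqref{gehring}, $[A-V]_{2,2B}\le C\epsilon[A]_{2,4B}+C_\epsilon[F_A]_{2,4B}^{1/2}$. For small $\epsilon$, (Q3) therefore applies with $f$ a multiple of $\cM(1_{4B_0}|F_A|^2)^{1/4}\in L^{4,\infty}$. This proves $A\in L^p_{\rm loc}(B_2)$.

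Next apply (Q3) with $\eta=0$ and
\[
f=C\epsilon\,\cM(1_{4B_0}|A|^{p_0})^{1/p_0}+C_\epsilon\,\cM(1_{4B_0}|F_A|)^{1/2}.
\]
Estimate $f$ by the maximal theorem, and $[A]_{2,4B_0}$ by Lemma \ref{approx}. If $r_0$ is the radius of $B_0$, the result is
\[
\int_{B_0}|A|^p\le C\epsilon^p\int_{8B_0}|A|^p+C_\epsilon\Big(r_0^{n-p}+\int_{8B_0}|F_A|^{p/2}\Big).
\]
Since $n>p$ and $\int_{B_{3/2}}|A|^p<\infty$, the theorem follows from (Q4).
\end{proof}

\begin{corollary}\label{gaugecpt}
\begin{enumerate}
\item Coulomb minimizers with curvature bounded in $L^{7/4}(B)$ are bounded in $L^{7/2}_{\rm loc}(B)$ and precompact in $L^3_{\rm loc}(B)$.
\item For each $\eta>0$ there is $\epsilon>0$ such that every $A\in\cA(B_2)$ with $\|F_A\|_{L^{7/4}(B_2)}\le\epsilon$ has a gauge $g$ on $B_1$ with $\int_{B_1}(|A^g|^2+|dA^g|)^{3/2}\le\eta$.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem \ref{lp} gives the bound in (1). The equations $d^*A=0$ and $dA=F_A-A\wedge A$ then give a bound in $W^{1,7/4}_{\rm loc}$. Precompactness follows from Rellich's theorem and interpolation.

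For (2), suppose $F_{A_j}\to0$ in $L^{7/4}$ and put $A_j$ in a minimal gauge. A subsequence converges in $L^3(B_1)$ to a flat form $a=u^{-1}du$. Then $A_j^{u^{-1}}=u(A_j-a)u^{-1}\to0$ in $L^3(B_1)$. By the formula for the curvature, its exterior derivative tends to zero in $L^{3/2}(B_1)$.
\end{proof}

\section{The $\epsilon$-regularity theorem}\label{epssec}
In this section we prove the regularity criterion that will be used for minimizers.

\begin{theorem}\label{eps}
There are $\epsilon_0,c,C>0$ with the following property. If $A$ is a minimizer in $B_r(x)$ and $\theta(x,r)\le\epsilon_0$, then on $B_{cr}(x)$ it is smooth in some gauge and $|F_A|\le Cr^{-2}$.
\end{theorem}

The gauge comes from an induction on scales, as in \cite{W18}. The equation is then treated in Morrey spaces, as in \cite{MR03,TT04}. Let $p=7/2$, and for $l=1,2,3$ put
\[
\|f\|_{M_l(B)}=\sup_{x,r}\Big(r^{p-n}\int_{B_r(x)\cap B}|f|^{p/l}\Big)^{l/p}.
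\]
H\"older's inequality gives $M_l\cdot M_{l'}\subseteq M_{l+l'}$. Since $3<p<n$, the Riesz potential of order one maps $M_3(\R^n)$ to $M_2(\R^n)$ and $M_2(\R^n)$ to $M_1(\R^n)$ by \cite{A75}. Calder\'on-Zygmund operators are bounded on $M_2(\R^n)$.

\begin{proposition}\label{morrey}
For each $\eta>0$ there is $\epsilon>0$ with the following property. If $A\in\cA(B_2)$ is in a minimal gauge and $\theta(x,r)\le\epsilon$ whenever $B_r(x)\subseteq B_2$, then $\|A\|_{M_1(B_1)}\le\eta$.
\end{proposition}
\begin{proof}
Put $\alpha(x,r)=r[A]_{2,B_r(x)}$. By (Q2) there is $\vartheta\in(0,1/2)$ such that flat Coulomb minimizers with $\alpha(x,r)$ small enough satisfy $\alpha(x,\vartheta r)\le\alpha(x,r)/2$.

Fix a small $\eta'>0$. If $\epsilon$ is small in terms of $\eta'$, then $\alpha(x,r)\le\eta'$ implies $\alpha(x,\vartheta r)\le\eta'$. Indeed, rescaled counterexamples with $\epsilon\to0$ would converge, by Corollary \ref{gaugecpt}, to a flat Coulomb minimizer contradicting the choice of $\vartheta$.

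Lemma \ref{radial} gives $\alpha(x,1)\le C\epsilon^{1/2}\le\eta'$ for $x\in B_1$. By induction, $\alpha(x,r)\le C\eta'$ for all $r\le1$. Theorem \ref{lp} gives $r[A]_{15/4,B_r(x)}\le C$ for $r\le1/2$. Interpolating between these two bounds proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eps}]
Take $B_r(x)=B_4$, and put $A$ in a minimal gauge on $B_2$. Define $N(B)=\|A\|_{M_1(B)}+\|F_A\|_{M_2(B)}$. By \eqref{mono} and Proposition \ref{morrey}, $N(B_1)$ is as small as we wish. The Coulomb and Yang-Mills equations give
\begin{equation}\label{laplace}
\Delta A=A*F_A+\nabla(A*A).
\end{equation}
On a ball $B\subseteq B_1$ write $A=H+R$, where $R$ is the Newton potential of $1_BA*F_A+\nabla(1_BA*A)$. Then $H$ is harmonic in $B$, and $\|R\|_{M_1}+\|\nabla R\|_{M_2}\le CN(B)^2$. Interior estimates for $H$ yield
\[
N(\vartheta B)\le C\big(\vartheta+N(B)\big)N(B),\qquad 0<\vartheta\le1/2 .
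\]
Choose first $\vartheta$ and then $\epsilon_0$ small, and iterate. We obtain $N(B_t(y))\le Ct^{3/4}$ for $y\in B_{1/2}$ and $t\le1/2$. Hence
\[
\fint_{B_t(y)}|A||F_A|\le Ct^{-3/2},\qquad\fint_{B_t(y)}|A|^2\le Ct^{-1/2}.
\]
Summation over dyadic annuli shows that the potential $R$ for $B=B_{1/2}$ is bounded there. So $|A|\le C$ on $B_{1/4}$. Now $dA\in L^2$ and $d^*A=0$ give $A\in W^{1,2}_{\rm loc}(B_{1/4})$, and \eqref{laplace} implies $|\Delta A|\le C(1+|\nabla A|)$. Linear elliptic theory then bounds all derivatives of $A$ on $B_{1/8}$.
\end{proof}

\section{Surgery and the universal energy bound}\label{sursec}
From now on $n\ge5$. In this section we construct comparison connections and prove Theorem \ref{local}(1). The following definition lets us treat interior and boundary points together.

\begin{definition}
A set $U$ is \emph{admissible} if $U=\R^n$, or if $U=\{x_n>\psi(x')\}$ with $\operatorname{Lip}\psi\le1$. We call $A\in\cA(B)$ a \emph{$U$-minimizer} if it minimizes $\YM(\cdot\,;B)$ under those compactly supported changes that vanish outside $U$. An \emph{exterior form} for $A$ is a $\mathfrak g$-valued $1$-form $A_0$ on $B$ such that $A=A_0$ on $B\setminus U$ and
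\[
\fe(A_0;B):=\int_B|A_0|^4+|dA_0|^2<\infty .
\]
When $U=\R^n$ we take $A_0=0$.
\end{definition}

\begin{theorem}\label{universal}
If $A$ is a $U$-minimizer in $B_2$ with exterior form $A_0$, then
\[
\YM(A;B_1)\le C\big(1+\fe(A_0;B_2)\big).
\]
\end{theorem}

The next lemma combines de Rham's regularization of forms with a maximal function truncation in the spirit of \cite{AF84}. It will play the role that Luckhaus' lemma \cite{L88} plays for harmonic maps.

\begin{lemma}[Surgery]\label{surgery}
Let $O$ be a bounded open set and $\sigma=\frac1{10}\dist(\cdot,\R^n\setminus O)$. Let $a$ be a $\mathfrak g$-valued $1$-form on a neighborhood of $\overline O$, with $a\in L^2$ and $da\in L^1$. Put $h=(|a|^2+|da|)1_O$. On the same neighborhood there is a form $T_Oa\in L^2$, with $dT_Oa\in L^1$, such that:
\begin{enumerate}
\item $T_Oa=a$ and $dT_Oa=da$ a.e.\ outside $O$;
\item $|T_Oa|^2+|dT_Oa|\le C\min\{\cM h,\sigma^{-2}\}$ a.e.\ in $O$;
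\item if $a$ vanishes outside an admissible set $U$, then so does $T_Oa$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $|z|\le3$ the maps $\Psi_z(x)=x+\sigma(x)z$ are uniformly bi-Lipschitz and fix the complement of $O$. Set
\[
Sa=\fint_{B_{1/4}(-e_n/2)}\Psi_z^*a\,dz .
\]
Bi-Lipschitz pull-back commutes with $d$, so $Sa\in L^2$ and $dSa=S\,da\in L^1$. Since $\nabla\sigma=0$ a.e.\ outside $O$, the form $Sa$ satisfies (1). It also satisfies (3): the vectors $z$ in use have $z_n\le-|z'|$, so $\Psi_z$ maps $\R^n\setminus U$ into itself.

For $x\in O$ let $\bar h(x)$ and $\hat h(x)$ be the averages of $h$ over $B_{\sigma(x)}(x)$ and $B_{3\sigma(x)}(x)$. Both are averages in $z$ of $h\circ\Psi_z$, so they are integrable on $O$. Moreover
\begin{equation}\label{Sbound}
|Sa|^2+|dSa|\le C\bar h\le C\hat h\le C\cM h\quad\text{in }O .
\end{equation}
Define
\[
Z=\{x\in O:\sigma(x)^2\bar h(x)>1\},\qquad \chi=\min\{1,\dist(\cdot,Z)/\sigma\},
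\]
with $\chi=1$ if $Z$ is empty. Let $T_Oa=\chi\,Sa$ in $O$, and $T_Oa=a$ elsewhere.

The function $\chi$ is locally Lipschitz in $O$, and $|d\chi|\le2\sigma^{-1}1_{\{0<\chi<1\}}$ a.e. Where $\chi>0$ we have $\bar h\le\sigma^{-2}$. If $\chi(x)<1$, there is $y\in Z$ with $|x-y|<\sigma(x)$. Then $\sigma(y)/\sigma(x)\in[0.9,1.1]$ and $B_{\sigma(y)}(y)\subseteq B_{3\sigma(x)}(x)$. Thus
\begin{equation}\label{large}
\hat h\ge c\,\sigma^{-2}\quad\text{on }\{\chi<1\}.
\end{equation}
By \eqref{Sbound} and \eqref{large}, each of $\chi^2|Sa|^2$, $\chi|dSa|$ and $|d\chi||Sa|$ is at most $C\min\{\hat h,\sigma^{-2}\}$. This proves (2).

It remains to check that $dT_Oa$ has no extra part on $\partial O$. Let $\omega=(1-\chi)Sa$ on $O$. Then $d\omega\in L^1(O)$, and \eqref{large} gives $|\omega|\le C\hat h^{1/2}1_{\{\chi<1\}}\le C\sigma\hat h$. Let $\zeta_\epsilon$ be a cutoff that is $0$ on $\{\sigma\le\epsilon\}$ and $1$ on $\{\sigma\ge2\epsilon\}$, with $|d\zeta_\epsilon|\le C/\epsilon$. Then
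\[
\int|d\zeta_\epsilon||\omega|\le C\int_{\{0<\sigma<2\epsilon\}}\hat h\longrightarrow0 .
\]
So the exterior derivative of the zero extension of $\omega$ is the zero extension of $d\omega$. Since $T_Oa=Sa-\omega$, the proof is complete.
\end{proof}

Next we adapt the minimal gauge to an exterior form.

\begin{lemma}\label{goodgauge}
Let $U$ be admissible and let $A\in\cA(B_{16})$ have exterior form $A_0$. There is a gauge $\gamma$ on $B_1$ such that $a=A^\gamma-A_0$ vanishes outside $U$ and
\begin{equation}\label{hbound}
\big\||a|^2+|da|\big\|_{L^{7/4}(B_1)}\le C\big(1+\YM(A;B_{16})+\fe(A_0;B_{16})\big)^{1/2}.
\end{equation}
Along a sequence with bounded energy, $\fe(A_{0,j};B_{16})\to0$, $\psi_j(0)=0$ and $\operatorname{Lip}\psi_j\to0$, the forms $a_j$ are precompact in $L^2(B_1)$.
\end{lemma}
\begin{proof}
Let $\tilde A=A^g$ be in a minimal gauge on $B_{16}$. If $B_1\subseteq U$, take $\gamma=g$. Otherwise use the folding map $J(x)=x-2(x_n-\psi(x'))_+e_n$. It sends $B_1$ into $B_8\setminus U$, fixes the complement of $U$, and is bi-Lipschitz on $U$. Put $k=g\circ J$ and $\gamma=gk^{-1}$. Since $dg=g\tilde A-A_0g$ outside $U$, we find
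\[
A^\gamma=k\,(\tilde A-J^*\tilde A)\,k^{-1}+J^*A_0 ,
\]
which equals $A_0$ outside $U$.

In both cases Theorem \ref{lp} with $p=7/2$, together with $dA^\gamma=F_{A^\gamma}-A^\gamma\wedge A^\gamma$, gives \eqref{hbound}. For the last assertion, Corollary \ref{gaugecpt} makes $\tilde A_j$ precompact in $L^2(B_8)$, and hence $J_j^*\tilde A_j$ precompact in $L^2(B_1)$. The maps $k_j$ are bounded in $W^{1,2}$, so they subconverge a.e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
Consider first a $U$-minimizer in $B_{16}$, and write $\fe=\fe(A_0;B_{16})$. Take $a$ from Lemma \ref{goodgauge}, and let $h=(|a|^2+|da|)1_{B_1}$. For $t\in(1/2,1)$, compare $A^\gamma$ with $A_0+T_{B_t}a$. By Lemma \ref{surgery} this is a competitor whenever the integral below is finite. Hence
\[
\YM(A;B_{1/2})\le C\fe+C\int_{B_t}\min\{\cM h(x),(t-|x|)^{-2}\}^2\,dx .
\]
Integrate in $t$, and use \eqref{onedim}, the maximal theorem and \eqref{hbound}. We obtain
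\[
\YM(A;B_{1/2})\le C\fe+C\int_{B_1} h^{3/2}\le C\fe+C\big(1+\YM(A;B_{16})+\fe\big)^{3/4}.
\]
Now let $A$ be as in the theorem, and let $\delta>0$. Scaling and Young's inequality give, for every $B_{16r}(x)\subseteq B_2$,
\[
\YM(A;B_{r/2}(x))\le\delta\,\YM(A;B_{16r}(x))+C_\delta\big(r^{n-4}+\fe(A_0;B_2)\big).
\]
The theorem follows from (Q4). The case $U=\R^n$ is Theorem \ref{local}(1).
\end{proof}

\section{Compactness of minimizers}\label{cptsec}
In this section we apply the surgery to thin annuli in order to exclude concentration of energy.

\begin{theorem}\label{compact}
Suppose either that $U_j=U=\R^n$, or that $U=\{x_n>0\}$ and $U_j=\{x_n>\psi_j(x')\}$ with $\psi_j(0)=0$ and $\operatorname{Lip}\psi_j\to0$. Let $A_j$ be $U_j$-minimizers in $B_1$ with bounded energy, with exterior forms satisfying $\fe(A_{0,j};B_1)\to0$. Assume that $A_j$ is bounded in $L^{7/2}(B_1)$ and that $A_j\to A$ in $L^2(B_1)$.

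Then $A$ is a $U$-minimizer that vanishes outside $U$, and $F_{A_j}\to F_A$ in $L^2_{\rm loc}(B_1)$.
\end{theorem}
\begin{proof}
The $L^2$ convergence gives $A\in\cA(B_1)$, $F_{A_j}\rightharpoonup F_A$ in $L^2$, and $A=0$ outside $U$. Let $A'\in\cA(B_1)$ vanish outside $U$ and agree with $A$ outside $B_{t_0}$. Fix $t_0<t_1<t_2<1$. We claim that
\begin{equation}\label{limsup}
\limsup_{j\to\infty}\YM(A_j;B_{t_1})\le\YM(A';B_{t_2}).
\end{equation}
Let $t_2\downarrow t_1$ in this inequality. The choice $A'=A$ gives strong convergence of the curvatures, and a general $A'$ gives minimality. So it suffices to prove \eqref{limsup}.

Take $\delta,\delta'>0$ with $\delta+2\delta'<\min\{t_1-t_0,1-t_2\}$. Let $\tau(x)=x-\delta'e_n$. Let $\xi(x_n)$ be a cutoff equal to $1$ for $x_n\le\delta'/2$ and to $0$ for $x_n\ge\delta'$. Put
\[
a_j=A_j-A_{0,j},\qquad b_j=\tau^*A'+(\xi-1)A_{0,j}.
\]
For large $j$ both forms vanish outside $U_j$. At almost every point one of $\tau^*A'$ and $\xi A_{0,j}$ vanishes. So the curvature of $A_{0,j}+b_j$ is $\tau^*F_{A'}+F_{\xi A_{0,j}}$, and the second term tends to zero in $L^2$.

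On $Q=B_{t_2+\delta}\setminus B_{t_1}$ we have $\tau^*A'=\tau^*A$. Therefore
\[
h_j=\big(|a_j|^2+|da_j|+|b_j|^2+|db_j|\big)1_Q
\]
satisfies $\limsup_j\int h_j^{7/4}\le L$, with $L$ independent of $\delta$ and $\delta'$.

For $t\in(t_1,t_2)$ let $O_t=B_{t+\delta}\setminus\overline{B_t}$, and let $\zeta_t$ be the linear radial cutoff between $B_t$ and $B_{t+\delta}$. The form $c=\zeta_tb_j+(1-\zeta_t)a_j$ satisfies $|c|^2+|dc|\le h_j+\delta^{-1}|a_j-b_j|$ on $O_t$. Compare $A_j$ with $A_{0,j}+T_{O_t}c$. Lemma \ref{surgery} and the maximal theorem give
\begin{align*}
\YM(A_j;B_{t_1})\le{}&\YM(\tau^*A';B_{t_2})+o(1)+C\delta^{-2}\|a_j-b_j\|_{L^2(Q)}^2\\
&+C\int_{O_t}\min\{\cM h_j,\dist(\cdot,\partial O_t)^{-2}\}^2 ,
\end{align*}
where $o(1)\to0$ as $j\to\infty$, uniformly in $t$. By Fubini's theorem and \eqref{onedim}, the integral of the last term over $t\in(t_1,t_2)$ is at most $C\delta^{1/2}\int(\cM h_j)^{7/4}$. Averaging in $t$, we find
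\[
\limsup_{j\to\infty}\YM(A_j;B_{t_1})\le\YM(\tau^*A';B_{t_2})+C\delta^{-2}\|A-\tau^*A\|_{L^2(Q)}^2+\frac{CL\delta^{1/2}}{t_2-t_1}.
\]
Letting $\delta'\to0$ and then $\delta\to0$ proves \eqref{limsup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(2)]
By Theorem \ref{universal} and a covering, the energies are bounded on $B_{7/4}$. Choose minimal gauges there. By Corollary \ref{gaugecpt}, a subsequence satisfies the hypotheses of Theorem \ref{compact} on $B_{3/2}$.
\end{proof}

\section{Local singular structure}\label{singsec}
In this section we prove Theorem \ref{local}(3). The method is that of Naber and Valtorta \cite{NV17}, which was applied to the strata of stationary connections in \cite{W16}. Strong compactness is what allows us to run it in dimension
\[
k=n-5
\]
instead of $n-4$. We include the details, since our connections do not live on a smooth bundle.

\begin{theorem}\label{cover}
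There are $\delta,C>0$ with the following property. If $A$ is a minimizer in $B_{200}$ and $0<s\le1$, then $S=\{x\in\overline{B_1}:\theta(x,\delta s)>\epsilon_0\}$ can be covered by $Cs^{-k}$ balls of radius $s$.
\end{theorem}

Throughout the section $A$ is a minimizer in $B_{200}$ and $F=F_A$. By Theorem \ref{universal}, $\theta(x,r)\le\Lambda=\Lambda(n,G)$ for $|x|\le5$ and $r\le20$. Let $\Theta(x)=\lim_{r\to0}\theta(x,r)$. Since $|F|^2$ is integrable,
\begin{equation}\label{null}
\cH^{k+1}(\{\Theta>0\})=0 .
\end{equation}
We shall use two consequences of \eqref{firstvar}, valid for any minimizer on a ball.
\begin{itemize}
\item If $\iota_vF=0$ for a constant vector $v$, the fields $X=\zeta v$ show that $\partial_v|F|^2=0$. So $\Theta$ is constant on segments parallel to $v$.
\item If $\iota_{z-y}F(z)=0$ for a.e.\ $z$, the fields $X=\zeta(z)(z-y)$ show that $|F|^2$ is homogeneous of degree $-4$ about $y$. So $\Theta$ is constant on open rays from $y$.
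\end{itemize}

For a measure $\mu$ define
\begin{align*}
\beta_\mu(y,r)^2&=r^{-k-2}\inf_P\int_{B_r(y)}\dist(x,P)^2\,d\mu(x),\\
W(y,r)&=r^{2-n}\int_{B_r(y)}|\iota_{z-y}F(z)|^2dz=\frac12\int_0^r(t/r)^{n-2}\,d\theta(y,t),
\end{align*}
where $P$ ranges over affine $k$-planes. The last equality is \eqref{mono}.

\begin{lemma}\label{beta}
There are $\tau,C>0$ such that, if $|y|\le1$, $r\le2$ and $\theta(y,\tau r)>\epsilon_0$, then every finite measure $\mu$ satisfies
\[
\beta_\mu(y,r)^2\le Cr^{-k}\int_{B_r(y)}W(x,2r)\,d\mu(x).
\]
\end{lemma}
\begin{proof}
Rescale $B_r(y)$ to $B_1$. For $\tau$ small there is $c>0$ such that
\[
\sum_{i=1}^{k+1}\int_{B_1}|\iota_{v_i}F|^2\ge c
\]
for all orthonormal $v_1,\dots,v_{k+1}$. Otherwise Theorem \ref{local}(2) produces a minimizer with $\Theta(0)\ge\epsilon_0$ and with $\iota_vF=0$ for all $v$ in a $(k+1)$-plane. This contradicts \eqref{null}.

Restrict $\mu$ to $B_1$ and let $\bar x$ be its barycenter. Let $\lambda_1\ge\dots\ge\lambda_n$ and $v_1,\dots,v_n$ be the eigenvalues and eigenvectors of $\int(x-\bar x)\otimes(x-\bar x)\,d\mu$. For every $z$ we have $\lambda_iv_i=\int\langle x-\bar x,v_i\rangle(x-z)\,d\mu(x)$. By the Cauchy-Schwarz inequality,
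\[
\lambda_i|\iota_{v_i}F(z)|^2\le\int|\iota_{x-z}F(z)|^2\,d\mu(x).
\]
Integrate over $z\in B_1$ and sum over $i\le k+1$. This gives $c\lambda_{k+1}\le C\int W(x,2)\,d\mu$. Finally, $\beta_\mu(0,1)^2=\sum_{i>k}\lambda_i\le n\lambda_{k+1}$.
\end{proof}

We recall the discrete Reifenberg theorem \cite[Theorem 3.4]{NV17}. There are $\delta_R(n)$ and $D(n)$ with the following property. Let $B_{r_i}(x_i)\subseteq B_2$ be disjoint balls and $\mu=\sum r_i^k\delta_{x_i}$. If
\[
\int_{B_R(w)}\int_0^R\beta_\mu(y,u)^2\,\frac{du}u\,d\mu(y)\le\delta_RR^k\quad\text{whenever }B_R(w)\subseteq B_2,
\]
then $\mu(B_1)\le D$. For $k=0$ this is elementary, since the hypothesis keeps the centers in $B_1$ a definite distance apart.

\begin{lemma}\label{packing}
There is $\eta>0$ with the following property. Let $r\le1$. Let $B_{r_i}(x_i)$ be finitely many disjoint balls with $r_i\le r$, whose centers lie in $\overline{B_1}$ and in a closed ball of radius $r$. Suppose that
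\[
\theta(x_i,\tau r_i)>\epsilon_0,\qquad\theta(x_i,20r)-\theta(x_i,2\eta r_i)\le\eta .
\]
Then $\sum r_i^k\le C(n)r^k$.
\end{lemma}
\begin{proof}
Let $\mu_t=\sum_{r_i\le t}r_i^k\delta_{x_i}$. We prove that $\mu_t(B_t(x))\le Dt^k$ for all $x$, by upward induction on $t\in\{2^{-l}r:l\ge0\}$. This is trivial for small $t$. Assume it for all smaller dyadic scales. By covering and disjointness,
\begin{equation}\label{rough}
\mu_u(B_u(x))\le C(n)u^k\quad\text{for all $x$ and all }u\le4t .
\end{equation}
Let $y$ be a center. Then $\beta_{\mu_t}(y,u)=0$ unless $B_u(y)$ contains a second center. In that case disjointness forces $r_i<u$ for all centers in $B_u(y)$, including $y$, and Lemma \ref{beta} applies. For $R\le2t$, Fubini's theorem and \eqref{rough} therefore give
\[
\int_{B_R(w)}\int_0^R\beta_{\mu_t}(y,u)^2\frac{du}u\,d\mu_t(y)\le C\sum_{x_i\in B_{2R}(w),\ r_i\le R}r_i^k\int_{r_i}^RW(x_i,2u)\,\frac{du}u .
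\]
The last integral is at most
\[
C\int_0^{2R}\min\{1,(u/r_i)^{n-2}\}\,d\theta(x_i,u)\le C(\eta+\Lambda\eta^{n-2}).
\]
By \eqref{rough} again, the whole expression is at most $C\eta R^k$. For small $\eta$ the discrete Reifenberg theorem, applied at scale $t$ to the centers in $B_t(x)$, completes the induction.
\end{proof}

In the next lemma a plane of dimension $-1$ means the empty set.

\begin{lemma}\label{spread}
Given $\rho,\eta\in(0,1)$ there is $\delta>0$ with the following property. Let $Y\subseteq\overline{B_5}$ and $E\le\Lambda$, and suppose that $\theta(\cdot,\delta)>\epsilon_0$ and $\theta(\cdot,20)\le E$ on $Y$. Suppose that $\{y\in Y:\theta(y,\delta)>E-\delta\}$ is not contained in the $\rho$-neighborhood of any affine $(k-1)$-plane. Then $\theta(\cdot,\eta)>E-\eta$ on $Y$. The same holds for every smaller $\delta$.
\end{lemma}
\begin{proof}
Suppose this fails along a sequence $\delta\to0$. Theorem \ref{local}(2) gives a limit minimizer in $B_{50}$, and points $y_0,\dots,y_k\in\overline{B_5}$ spanning a $k$-plane $P$, with $\theta(y_i,t)=E$ for all $t\le20$. It also gives $y\in\overline{B_5}$ with $\Theta(y)\ge\epsilon_0$ and $\theta(y,\eta)\le E-\eta$.

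By \eqref{mono}, $\iota_{z-y_i}F=0$ in $B_{15}$ for each $i$. Hence $\iota_vF=0$ there for all $v$ parallel to $P$, and $\Theta=E$ on $P\cap B_{15}$. So $y\notin P$. Moving $y$ parallel to $P$ and along the ray from $y_0$, we find a piece of a $(k+1)$-plane on which $\Theta\ge\epsilon_0$. This contradicts \eqref{null}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
Take $\eta$ from Lemma \ref{packing}, and a small $\rho=\rho(n)$ to be fixed below. Then take $\delta\le\min\{\rho,\tau\}$ from Lemma \ref{spread}. Let $N(Y)$ be the least number of balls of radius $s$ that cover $Y$.

For $E\le\Lambda$ let $\mathcal P(E)$ be the supremum of $(s/r)^kN(Y)$ over all $r\in[s,1]$ and all $Y\subseteq S$ that lie in a closed ball of radius $r$ and satisfy $\theta(\cdot,20r)\le E$. This number is finite, and it is zero for $E\le\epsilon_0$. We shall prove
\begin{equation}\label{recursion}
\mathcal P(E)\le\tfrac12\mathcal P(E)+C\big(1+\mathcal P(E-\delta)\big),
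\end{equation}
with $C$ independent of $s$. Iteration then gives $\mathcal P(\Lambda)\le C$, which is the theorem.

Fix such $Y$ and $r$, and put $s_*=20s/\delta$. If $r\le s_*$, then $N(Y)\le C$. So assume $r>s_*$. For $y\in Y$ let
\[
H(y,t)=\{z\in Y\cap\overline{B_{5t}(y)}:\theta(z,\delta t)>E-\delta\}.
\]
Let $t_y$ be the largest $t\in\{r,r/2,r/4,\dots\}$ such that either $t\le s_*$, or $H(y,t)$ lies in the $\rho t$-neighborhood of a $(k-1)$-plane. If $t_y<r$, Lemma \ref{spread} at scale $2t_y$ gives $\theta(y,2\eta t_y)>E-\eta$.

By Vitali's lemma there are finitely many disjoint balls $B_{t_i}(y_i)$, with $t_i=t_{y_i}$, such that the balls $B_{5t_i}(y_i)$ cover $Y$. At most $C(n)$ of them have $t_i=r$, and Lemma \ref{packing} applies to the rest. So $\sum t_i^k\le C(n)r^k$.

If $t_i\le s_*$, then $N(Y\cap B_{5t_i}(y_i))\le C$. Otherwise $H(y_i,t_i)$ is covered by $C(n)\rho^{1-k}$ balls of radius $\rho t_i\ge s$. On the rest of $Y\cap B_{5t_i}(y_i)$ we have $\theta(\cdot,\delta t_i)\le E-\delta$, and we cover this set by $C\delta^{-n}$ balls of radius $\delta t_i/20\ge s$. In both cases
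\[
N(Y\cap B_{5t_i}(y_i))\le\Big(C(n)\rho\,\mathcal P(E)+C\mathcal P(E-\delta)+C\Big)(t_i/s)^k .
\]
Summing over $i$ and choosing $\rho(n)$ small proves \eqref{recursion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(3)]
By covering and scaling we may assume that $A$ is a minimizer in $B_{200}$. By Theorem \ref{eps}, the set $S$ of Theorem \ref{cover} contains $\Sing A\cap\overline{B_1}$, and $|F|\le Cs^{-2}$ a.e.\ on $B_1\setminus S$. Since $|B_s(S)|\le Cs^5$, both estimates follow.

The measure $\mu=\cH^k\llcorner(\Sing A\cap\overline{B_1})$ is thus finite. By scaling, $\mu(B_r(x))\le Cr^k$ for all $x$ and all $r\le1$. Lemma \ref{beta} and Fubini's theorem give
\[
\int\!\!\int_0^1\beta_\mu(y,r)^2\frac{dr}r\,d\mu(y)\le C\int\!\!\int_0^1W(x,2r)\frac{dr}r\,d\mu(x)\le C\Lambda\,\mu(\overline{B_1})<\infty .
\]
By Azzam and Tolsa \cite{AT15}, a set of finite $\cH^k$ measure for which $\int_0^1\beta_\mu^2\,dr/r$ is finite almost everywhere is countably $k$-rectifiable. For $k=0$ the set is finite and there is nothing to prove.
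\end{proof}

\section{Global estimate of the singular set}\label{glsec}
In this section we prove Theorem \ref{main}. The main step is the following criterion near the boundary.

\begin{theorem}\label{criterion}
There are $K\ge1$ and $\epsilon_1,r_1>0$ with the following property. Let $A$ minimize $\YM(\cdot\,;B_1)$ on $\cA_\phi$. If $y\in\Sph^{n-1}$, $0<r\le r_1$ and
\begin{equation}\label{smallbdry}
r^{7/2}\fint_{\Sph^{n-1}\cap B_{Kr}(y)}|F_\phi|^{7/4}\le\epsilon_1,
\end{equation}
then $(1-r)y$ is a regular point of $A$.
\end{theorem}

Let us first deduce the main theorem from it.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Existence.} Let $A_j\in\cA_\phi$ be a minimizing sequence, and let $\tilde A_j=A_j^{g_j}$ be in a minimal gauge on $B_2$. By Corollary \ref{gaugecpt} a subsequence converges in $L^2(B_{3/2})$ to a weak connection $\tilde A$, and the curvatures converge weakly. So $\YM(\tilde A;B_1)$ is at most the infimum.

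On $B_{3/2}\setminus\overline{B_1}$ the forms $dg_j=g_j\tilde A_j-\hat\phi g_j$ are bounded in $L^2$. Hence $g_j$ subconverges there to a gauge $g$ with $\tilde A=\hat\phi^g$. Extend $g$ over $B_1$ by (Q1). Then $\tilde A^{g^{-1}}$, continued by $\hat\phi$, is a minimizer in $\cA_\phi$.

\emph{The linear law.} Let $A$ be any minimizer. Theorem \ref{local} gives rectifiability. After scaling it also gives
\begin{equation}\label{whitney}
\cH^{n-5}(\Sing A\cap B_t(x))\le Ct^{n-5}\quad\text{whenever }B_{2t}(x)\subseteq B_1 .
\end{equation}
Let $f=\cM(|F_\phi|^{7/4})^{4/7}$, with the maximal function taken on the sphere. Then $\|f\|_{L^2}\le C\|F_\phi\|_{L^2}$. If $x$ is singular and $r=1-|x|\le r_1$, then \eqref{smallbdry} fails at $y=\pi(x)$. Consequently $f\ge cr^{-2}$ on $\Sph^{n-1}\cap B_r(y)$.

For $2^{-i}\le r_1$ let $\Sigma_i$ be the set of singular points with $2^{-i-1}<1-|x|\le2^{-i}$. Choose a maximal $2^{-i-3}$-separated subset of $\Sigma_i$, with $N_i$ points. The corresponding spherical caps have bounded overlap, so $N_i2^{-i(n-1)}\le C|\{f\ge c4^i\}|$. By \eqref{whitney},
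\[
\sum_i\cH^{n-5}(\Sigma_i)\le C\sum_iN_i2^{-i(n-5)}\le C\sum_i16^i\,|\{f\ge c4^i\}|\le C\int_{\Sph^{n-1}}|F_\phi|^2 .
\]
The remaining singular points lie in $B_{1-r_1/2}$, and their measure is at most $C$ by \eqref{whitney}. If there is such a point, then $\YM(A;B_1)\ge c$ by Theorem \ref{eps}. Comparison with \eqref{cone} then gives $\int|F_\phi|^2\ge c$. This proves \eqref{linearlaw}.

Finally let $F_\phi\in L^{(n-1)/2}$. By H\"older's inequality the left side of \eqref{smallbdry} tends to zero with $r$, uniformly in $y$. So the singular points in $B_1$ stay away from the sphere.
\end{proof}

It remains to prove Theorem \ref{criterion}. We need a quantitative Liouville theorem on the half space. Its last step is the argument by which Hardt and Lin \cite{HL87} exclude boundary tangent maps.

\begin{proposition}\label{liouville}
For each $\eta>0$ there are $R\ge4$ and $\epsilon>0$ with the following property. Let $U=\{x_n>\psi(x')\}$ with $\psi(0)=0$ and $\operatorname{Lip}\psi\le\epsilon$. If $A$ is a $U$-minimizer in $B_R$ with an exterior form satisfying $\fe(A_0;B_R)\le\epsilon$, then $\YM(A;B_2)\le\eta$.
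\end{proposition}
\begin{proof}
Take counterexamples $A_j$ with $R_j\to\infty$ and $\epsilon_j\to0$, and let $U_\infty=\{x_n>0\}$. Apply Theorem \ref{universal}, Lemma \ref{goodgauge} and Theorem \ref{compact} on larger and larger balls, and pass to a diagonal subsequence. For each integer $m$ we obtain a limit $A^{(m)}$ on $B_m$, which is a $U_\infty$-minimizer vanishing outside $U_\infty$. The limit
\[
\theta_\infty(t)=\lim_j\theta_{A_j}(0,t)
\]
exists for all $t>0$, and equals $\theta_{A^{(m)}}(0,t)$ for $t<m$. It is bounded for $t\ge1$ by Theorem \ref{universal}, and $\theta_\infty(2)>0$.

Radial vector fields preserve $U_\infty$, so \eqref{mono} holds at $y=0$ for these limits. Thus $\theta_\infty(t)$ increases to some $\bar\theta\in(0,\infty)$. Rescale $A^{(16m)}$ to $B_{16}$, and apply Lemma \ref{goodgauge} and Theorem \ref{compact} as $m\to\infty$. We get a $U_\infty$-minimizer $\bar A$ in $B_1$, vanishing outside $U_\infty$, with $\theta_{\bar A}(0,t)=\bar\theta$ for all $t<1$. By \eqref{mono}, $\iota_xF_{\bar A}=0$.

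Let $X=\zeta(|x|)e_n$. Here $\zeta$ is smooth, equals $1$ on $[0,1/4]$ and $0$ on $[1/2,\infty)$, and has $\zeta'<0$ in between. For $t\ge0$ the form $\Phi_{-t}^*\bar A$ vanishes outside $U_\infty$, so it is a competitor. By \eqref{firstvar} and $\iota_xF_{\bar A}=0$,
\[
0\le\int_{U_\infty\cap B_1}|F_{\bar A}|^2\,\zeta'(|x|)\,\frac{x_n}{|x|}.
\]
Hence $F_{\bar A}=0$ on $B_{1/2}\setminus B_{1/4}$. Since $n>4$, this contradicts $\theta_{\bar A}(0,1/4)=\theta_{\bar A}(0,1/2)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Take $R$ and $\epsilon\le1/10$ from Proposition \ref{liouville} with $\eta=2^{4-n}\epsilon_0$, and let $K=10R$. Move $y$ to the origin, dilate by $1/r$, and rotate so that $(1-r)y$ becomes $e_n$. We keep the names $A$ and $\phi$, and write $\pi$ for the nearest point projection onto the rescaled sphere. If $r_1$ is small, the rescaled ball agrees in $B_{10R}$ with a set $U=\{x_n>\psi(x')\}$, where $\psi(0)=0$ and $\operatorname{Lip}\psi\le\epsilon$. Then $A$ is a $U$-minimizer in $B_{3R}$.

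Assumption \eqref{smallbdry} does not control the $L^2$ norm of the curvature outside $U$. So we first replace the connection there.

Let $\eta'>0$. Apply Corollary \ref{gaugecpt}(2), in dimension $n-1$, to $\phi$ in the coordinates $|x'|<8R$. If $\epsilon_1$ is small in terms of $\eta'$ and $R$, we get a gauge $g$ on $\Gamma=\partial U\cap\{|x'|<4R\}$ such that
\[
h_\phi=(|\phi^g|^2+|d\phi^g|)1_\Gamma\quad\text{satisfies}\quad\int_\Gamma h_\phi^{3/2}\le\eta' .
\]
After applying $g\circ\pi$ to $A$ on $B_{3R}$, we have $A=a:=\pi^*(\phi^g)$ outside $U$. Let $O_+=B_{2R}\cap U$ and $O_-=B_{2R}\setminus\overline U$, and put
\[
\omega_\pm=T_{O_\pm}a-a,\qquad A_0=a+\omega_++\omega_-,\qquad \tilde A=A+\omega_- .
\]
By Lemma \ref{surgery}, $\omega_\pm\in L^2$ and $d\omega_\pm\in L^1$, and both vanish outside $O_\pm$. So $\tilde A=A$ in $U$ and $\tilde A=A_0$ outside $U$.

On $B_{2R}$ we have $|a|^2+|da|\le Ch_\phi\circ\pi$. The maximal functions in Lemma \ref{surgery} are therefore bounded by $C(\cM h_\phi)\circ\pi$, where $\cM h_\phi$ is taken on $\partial U$. In $B_R\cap O_\pm$ the distance to $\partial O_\pm$ equals the distance to $\partial U$. Integrating along normal lines and using \eqref{onedim}, we obtain
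\[
\fe(A_0;B_R)\le C\int_\Gamma\int_0^\infty\min\{\cM h_\phi,s^{-2}\}^2\,ds\le C\int_\Gamma(\cM h_\phi)^{3/2}\le C\eta' .
\]
In particular $\tilde A\in\cA(B_R)$. It is a $U$-minimizer there: subtracting $\omega_-$ turns a competitor for $\tilde A$ into a competitor for $A$ with the same energy in $U$.

Choose $\eta'$ with $C\eta'\le\epsilon$. Proposition \ref{liouville} gives $\YM(\tilde A;B_2)\le\eta$. Since $B_{1/2}(e_n)\subseteq U$, we get $\theta_A(e_n,1/2)\le\epsilon_0$. By Theorem \ref{eps}, $e_n$ is a regular point.
\end{proof}

\section*{Appendix}
The weak connections of \cite{PR17,PR18} are those $A\in\cA$ whose restrictions to almost all four-dimensional slices are locally gauge equivalent to $W^{1,2}$ forms. We check that every $A\in\cA$ has this property. In coordinates that flatten the slices, mollification and Fubini's theorem show that almost every restriction is a weak connection. So it is enough to prove the following.

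\begin{lemma}
In dimension four, every weak connection is locally gauge equivalent to a $W^{1,2}$ form.
\end{lemma}
\begin{proof}
Here $\theta(x,r)=\int_{B_r(x)}|F_A|^2$, so Proposition \ref{morrey} applies on small balls. After rescaling and a change of gauge, $d^*A=0$ and $\|A\|_{M_1(B_1)}\le\eta$.

Let $\zeta\in C_c^\infty(B_1)$ and $f=(d+d^*)(\zeta A)\in L^{7/4}$. Then $\zeta A=\mathcal Gf$, where $\mathcal G$ is convolution with the fundamental solution of $d+d^*$. Put $\mathcal Kf=1_{B_1}A\wedge\mathcal Gf$. The formula for the curvature gives
\[
f+\mathcal Kf=\zeta F_A+d\zeta*A\in L^2\cap L^{7/4}.
\]
The Fefferman-Phong inequality \cite{CF90} gives $\||A|w\|_{L^s(B_1)}\le C\eta\|\nabla w\|_{L^s(\R^4)}$ for $1<s<7/2$ and $w$ in the homogeneous Sobolev space. So for small $\eta$ the operator $\mathcal K$ is a contraction on both $L^{7/4}$ and $L^2$. The Neumann series shows that $f\in L^2$, and hence $\zeta A\in W^{1,2}$.
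\end{proof}

\begin{thebibliography}{MMS19}

\bibitem[A75]{A75} D.~R. Adams, \emph{A note on Riesz potentials}, Duke Math. J. 42 (1975).

\bibitem[AF84]{AF84} E.~Acerbi and N.~Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984).

\bibitem[AL88]{AL88} F.~Almgren and E.~Lieb, \emph{Singularities of energy minimizing maps from the ball to the sphere: examples, counterexamples, and bounds}, Ann. of Math. 128 (1988).

\bibitem[AT15]{AT15} J.~Azzam and X.~Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. 25 (2015).

\bibitem[CF90]{CF90} F.~Chiarenza and M.~Frasca, \emph{A remark on a paper by C.~Fefferman}, Proc. Amer. Math. Soc. 108 (1990).

\bibitem[CN13]{CN13} J.~Cheeger and A.~Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013).

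\bibitem[CP98]{CP98} L.~Caffarelli and I.~Peral, \emph{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. 51 (1998).

\bibitem[CR24]{CR24} R.~Caniato and T.~Rivi\`ere, \emph{Coulomb gauges and regularity for stationary weak Yang-Mills connections in supercritical dimension}, arXiv:2411.19910.

\bibitem[G83]{G83} M.~Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

\bibitem[HKL88]{HKL88} R.~Hardt, D.~Kinderlehrer and F.-H. Lin, \emph{Stable defects of minimizers of constrained variational principles}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988).

\bibitem[HL87]{HL87} R.~Hardt and F.-H. Lin, \emph{Mappings minimizing the $L^p$ norm of the gradient}, Comm. Pure Appl. Math. 40 (1987).

\bibitem[K26]{K26} J.~Krantz, \emph{Partial regularity of stable stationary harmonic maps into compact Lie groups}, arXiv:2609.35731.

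\bibitem[L88]{L88} S.~Luckhaus, \emph{Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold}, Indiana Univ. Math. J. 37 (1988).

\bibitem[M92]{M92} A.~Marini, \emph{Dirichlet and Neumann boundary value problems for Yang-Mills connections}, Comm. Pure Appl. Math. 45 (1992).

\bibitem[MMS19]{MMS19} K.~Mazowiecka, M.~Mi\'skiewicz and A.~Schikorra, \emph{On the size of the singular set of minimizing harmonic maps into the 2-sphere in dimension four and higher}, arXiv:1902.03161.

\bibitem[MR03]{MR03} Y.~Meyer and T.~Rivi\`ere, \emph{A partial regularity result for a class of stationary Yang-Mills fields in high dimension}, Rev. Mat. Iberoamericana 19 (2003).

\bibitem[NV17]{NV17} A.~Naber and D.~Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).

\bibitem[P15]{P15} M.~Petrache, \emph{A singular radial connection over $B^5$ minimizing the Yang-Mills energy}, Calc. Var. Partial Differential Equations 54 (2015).

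\bibitem[PR17]{PR17} M.~Petrache and T.~Rivi\`ere, \emph{The resolution of the Yang-Mills Plateau problem in super-critical dimensions}, Adv. Math. 316 (2017).

\bibitem[PR18]{PR18} M.~Petrache and T.~Rivi\`ere, \emph{The space of weak connections in high dimensions}, arXiv:1812.04432.

\bibitem[S18]{S18} Z.~Shen, \emph{Periodic homogenization of elliptic systems}, Birkh\"auser, 2018.

\bibitem[S96]{S96} L.~Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Birkh\"auser, 1996.

\bibitem[SU82]{SU82} R.~Schoen and K.~Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. 17 (1982).

\bibitem[SU84]{SU84} R.~Schoen and K.~Uhlenbeck, \emph{Regularity of minimizing harmonic maps into the sphere}, Invent. Math. 78 (1984).

\bibitem[T00]{T00} G.~Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. 151 (2000).

\bibitem[TT04]{TT04} T.~Tao and G.~Tian, \emph{A singularity removal theorem for Yang-Mills fields in higher dimensions}, J. Amer. Math. Soc. 17 (2004).

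\bibitem[U82]{U82} K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).

\bibitem[W16]{W16} Y.~Wang, \emph{Quantitative stratification of stationary connections}, arXiv preprint, 2016.

\bibitem[W18]{W18} Y.~Wang, \emph{Sharp estimate of global Coulomb gauge}, arXiv preprint, August 2018.

\end{thebibliography}

\end{document}
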